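\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bdy}{\partial}
\newcommand{\from}{\colon}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lt}{\operatorname{left}}
\newcommand{\gp}[2]{(#1 \cdot #2)}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{restateA}{Theorem~\ref{Thm:Asdim}}
\newtheorem*{restateB}{Theorem~\ref{Thm:Trees}}
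\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{claim*}{Claim}

\begin{document}

\title[The free factor complex]{On the asymptotic dimension of the
  free factor complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the free factor complex of a finitely generated free
group has finite asymptotic dimension, bounded by a quadratic function
of the rank.  The proof reads folding paths backwards, as splitting
sequences, and uses \emph{wide loops}, \emph{deep words}, and
\emph{induced tracks}.

We also show that the boundary of the complex has finite capacity
dimension, that the complex embeds quasi-isometrically in a finite
product of trees, and that the intersection graph has finite
asymptotic dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:Intro}

The free factor complex $\calF_n$ is to $\Out(F_n)$ what the curve
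complex is to the mapping class group.  It is Gromov
hyperbolic~\cite{BF14} but not locally finite, so hyperbolicity gives
no bound on its asymptotic dimension.  For the curve complex,
finiteness is a theorem of Bell and Fujiwara~\cite{BellFujiwara08}.  It
is a key input to the corresponding theorem for mapping class
groups~\cite{BBF15}.  Bestvina and Bromberg~\cite{BB19} later gave a
linear bound, using train track splitting sequences.

For free groups, Bestvina, Horbez, and Wade~\cite{BHW20} proved that
the boundary of $\calF_n$ has topological dimension at most $2n - 2$.
They left open whether $\calF_n$ has finite asymptotic dimension, and
whether its boundary has finite capacity dimension.  To our knowledge
both questions have remained open.  We answer them by means of a
structure theorem (Theorem~\ref{Thm:Structure}) for the set of vertices
far from a base point.  The main consequence is the following.

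\begin{restateA}
For every $n \geq 3$ the free factor complex $\calF_n$ has asymptotic
dimension less than $36n^2$.  Moreover, the covers witnessing this at
scale $r$ have diameter bounded by an affine function of $r$.
\end{restateA}

Combining the structure theorem with a result of Buyalo~\cite{Buyalo06}
gives more, and halves the bound.

\begin{restateB}
For every $n \geq 3$ set $\sN = (3n - 3)(6n - 7)$.  The boundary $\bdy
\calF_n$ has capacity dimension at most $\sN - 1$.  The complex
$\calF_n$ embeds quasi-isometrically in a product of $\sN$ simplicial
trees, and so has asymptotic dimension at most $\sN < 18n^2$.
\end{restateB}

In Theorem~\ref{Thm:Quotient} we also bound the asymptotic dimension of
the intersection graph, another case raised in~\cite{BHW20}.  We do not
treat the cyclic splitting and free splitting complexes; see
Remark~\ref{Rem:Other}.

The method has parallels in the work of Masur, Mosher, and
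Schleimer~\cite{MMS12} on splitting sequences of train tracks.  They
single out the \emph{wide} curves, which have bounded combinatorics,
and they surger any other route to find a carried loop.  They then
follow a splitting sequence through an \emph{induced track}, made of
the branches that are really used.  That track can pass to a subtrack
only a bounded number of times.

Our surgery shows that a long route in one graph of a splitting
sequence crosses every branch of the previous graph.  It follows that
two sequences heading in the same direction in $\calF_n$ spell the same
words, up to a bounded delay.  This holds even when the sequences are
far apart in Outer space.  We then fix one graph of a sequence and let
the induced track record how later branches run through it.  This track
can grow only $O(n^2)$ times.  Whenever it pauses, the delay is
harmless, and the two sequences determine \emph{exactly} the same set
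of \emph{deep words}.  These sets index our covers.

Some other ideas are borrowed.  The link between legal segments and
position in $\calF_n$ is due to Bestvina and Feighn~\cite{BF14}.
Lemma~\ref{Lem:Cross} is an easy relative of the Two Over All theorem
of Handel and Mosher~\cite{HM22}.  Waiting for a bounded invariant of a
splitting sequence to stabilize is also part of the strategy
of~\cite{BB19}.  The final decomposition into annuli is Gromov's, as
used in~\cite{BellFujiwara08}.  We need neither the description of
$\bdy \calF_n$ by trees nor the index theory used in~\cite{BHW20}.

\section{Background}
\label{Sec:Back}

Fix $n \geq 3$.  Unless stated otherwise, all constants depend only on
$n$.

\subsection{Coarse geometry}

The \emph{multiplicity} of a cover is the largest number of its members
that contain a common point.  A metric space has \emph{asymptotic
dimension} at most $m$ if, for every $r$, it has a cover by uniformly
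bounded sets, of multiplicity at most $m + 1$, so that every ball of
radius $r$ lies in some member.

A metric space has \emph{capacity dimension} at most $m$ if there is $c
> 0$ with the following property.  For all small $s$ there is an open
cover by sets of diameter at most $s$, of multiplicity at most $m + 1$,
so that every ball of radius $cs$ lies in some member.

Given a base point $o$ we write $|x| = d(o, x)$ and
\[
\gp{x}{y} = \tfrac{1}{2} \big( |x| + |y| - d(x, y) \big).
\]
Note that $\gp{x}{y} \leq |x|$, and that moving $x$ a distance $r$
changes $\gp{x}{y}$ by at most $r$.  A geodesic space is
\emph{$\delta$--hyperbolic} if $\gp{x}{z} \geq \min \{ \gp{x}{y},
\gp{y}{z} \} - \delta$ for all $x, y, z$ and all base points.  For
\emph{unparameterized quasi-geodesics} see~\cite[Section~2.1]{MMS12}.

\subsection{Graphs and folding paths}

A \emph{graph} $G$ is a finite connected metric graph, with all
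valences at least three, marked by an identification of $\pi_1(G)$ with
$F_n$.  We call its edges \emph{branches}; there are at most $3n - 3$
of them.  Their total length is $\vol(G)$.  A nontrivial element $z$
has an axis in the universal cover $\widetilde{G}$, and a translation
length $\ell_G(z)$.  Fix, once and for all, a rose $R$ with petals of
length one.

By a \emph{folding path} we mean a greedy folding path $(G_s)$, in the
sense of~\cite[Section~2]{BF14}, that ends at $R$.  It comes with
homotopy equivalences $G_s \to G_u$, for $s \leq u$, which respect
markings and composition.  We scale the graphs so that these maps are
local isometries on branches.  Thus the maps are $1$--Lipschitz and
volume decreases along the path.

A path or loop in $G_s$ is \emph{legal} if its image in $R$ is
immersed.  A \emph{route} is a legal path, in $G_s$ or in
$\widetilde{G}_s$.  Its endpoints need not be vertices.  Branches are
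routes, and every route can be extended in both directions.  The image
of a route in a later graph is a route of the same length.  The image
in $R$ is the \emph{trace} of the route.

A \emph{candidate} is a legal loop which is an embedded circle, a
figure-eight, or a barbell.  It is primitive, as it crosses some branch
exactly once.  Every $G_s$ has a candidate.  Indeed, legal loops exist
and are exactly the loops maximally stretched by the map to $R$, and
the maximal stretch is attained by a loop of one of these three
shapes~\cite[Proposition~3.15]{FM11}.

\subsection{The free factor complex}

The vertices of $\calF = \calF_n$ are the conjugacy classes of proper
nontrivial free factors of $F_n$.  Edges correspond to inclusions.  We
work with the vertex set and its path metric $d$.  A primitive
conjugacy class is identified with the factor it generates.

For every graph $G$ choose a vertex of $\calF$ represented by a proper
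subgraph.  We write $G$ for this vertex in distances and Gromov
products.  Our base point $o$ is the vertex chosen for $R$.

Suppose that $(G_s)$ is a folding path and $z$ is primitive.
Following~\cite[Section~6]{BF14}, let $\lt(z)$ be the infimum of the
times $s$ at which the axis of $z$ in $\widetilde{G}_s$ contains a
route of length $3\vol(G_s)$.  The next theorem collects what we need
about $\calF$.

\begin{theorem}[Bestvina--Feighn, Dowdall--Taylor]
\label{Thm:BF}
There is a constant $\sK \geq 1$ with the following properties.
\begin{enumerate}
\item
$\calF$ is $\sK$--hyperbolic.
\item
Every vertex represented by a subgraph of $G$ is within $\sK$ of $G$.
If $z$ is primitive, $L \geq 1$, and $\ell_G(z) \leq L \vol(G)$, then
$d(z, G) \leq \sK L$.
\item
Every vertex is within $\sK$ of the initial graph of some folding path.
\item
Every folding path gives a $\sK$--unparameterized quasi-geodesic in
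$\calF$, and for $s \leq u$ we have
\[
d(G_s, G_u) \leq \sK + \sK \log \big( \vol(G_s) / \vol(G_u) \big).
\]
\item
For every folding path and every primitive $z$, the graph $G_{\lt(z)}$
is within $\sK$ of any point of the path closest to $z$ in $\calF$.
\end{enumerate}
\end{theorem}

Item (1) and the first half of (4) are in~\cite[Theorem~9.3]{BF14}.
Item (2) and the second half of (4) are in~\cite[Section~3]{BF14}, and
(3) follows from~\cite[Proposition~2.5]{BF14}.  Item (5)
is~\cite[Lemma~4.2]{DT18}, where a graph is projected in place of $z$.
Apply it to a rose having $z$ as a petal, and use the fact that the
projection is coarsely Lipschitz~\cite[Section~6]{BF14}.

\subsection{Bounded cancellation}

Suppose that $G$ precedes $G'$ on a folding path.  Let $f \from
\widetilde{G} \to \widetilde{G}'$ be the equivariant lift of the map
between them and set $V = \vol(G)$.  The bounded cancellation
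lemma~\cite[Lemma~3.1]{BFH97} says that
\begin{equation}
\label{Eqn:BCC}
f([p, q]) \text{ lies in the closed $V$--neighborhood of } [f(p), f(q)]
\end{equation}
for all $p, q \in \widetilde{G}$.  We record some standard
consequences.

\begin{lemma}
\label{Lem:Cancel}
Let $A \subset \widetilde{G}$ and $A' \subset \widetilde{G}'$ be the
axes of a nontrivial element $z$.  Let $P \subset \widetilde{G}$ be a
route of length greater than $2V$, and let $P^-$ be the result of
removing length $V$ from each end of $P$.
\begin{enumerate}
\item
$f(A)$ contains $A'$ and lies within $V$ of $A'$.
\item
If $P \subset A$ then $f(P^-) \subset A'$.
\item
If $f(P) \subset A'$ then $P^- \subset A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $f(A)$ is connected and $z$--invariant, so it contains $A'$.
For $p \in A$, apply \eqref{Eqn:BCC} to $[z^{-k}p, z^k p]$ with $k$
large.  This shows that $f(p)$ is within $V$ of $A'$ and proves (1).

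Note that $f$ embeds $P$ isometrically.  If $P \subset A$ then both
ends of the segment $f(P)$ are within $V$ of the line $A'$.  As
$\widetilde{G}'$ is a tree, (2) follows.

Suppose now that $f(P) \subset A'$.  Let $p, p'$ be the endpoints of
$P$.  By (1) there is $a \in A$ with $f(a) = f(p)$.  By
\eqref{Eqn:BCC}, all of $f([p, a])$ is within $V$ of $f(p)$.  So the
point of $P$ closest to $a$ is within $V$ of $p$.  Choose $a' \in A$
for $p'$ in the same way.  Then $P^- \subset [a, a'] \subset A$.
\end{proof}

\section{Splitting sequences and wide loops}
\label{Sec:Wide}

\subsection{Wide loops}

\begin{definition}
An immersed edge path or loop in a graph $G$ is \emph{wide} if it
crosses each oriented branch at most once.
\end{definition}

Thus a wide path or loop crosses at most $6n - 6$ branches, counted
with multiplicity, and has length at most $2\vol(G)$.  Candidates are
wide.

\begin{lemma}
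\label{Lem:WideNear}
There is a constant $\sK'$ with the following property.  If a wide loop
in $G$ is conjugate into a proper free factor $X$, then $d(X, G) \leq
\sK'$.
\end{lemma}

\begin{proof}
Ignoring metrics, there are only finitely many pairs consisting of a
graph and a wide loop, up to the action of $\Out(F_n)$.  So the
smallest free factor containing the loop is at bounded distance from
$G$.  In $\calF$ this factor is equal or adjacent to $X$.
\end{proof}

\subsection{Splitting sequences}

Set $\sM = 42n$.  We now sample a folding path, in reverse, at evenly
spaced distances from $o$.

\begin{lemma}
\label{Lem:Sequence}
There is a constant $\sB \geq \max \{ \sK', \sK\sM \}$ so that, with
$\Delta = 10\sB$, the following holds.  For every vertex $x$ there are
graphs
\[
R = G_0, G_1, \ldots, G_k, \qquad k = \lfloor |x| / \Delta \rfloor,
\]
appearing in reverse order on a folding path, so that for all $j$ and
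all primitive $z$:
\begin{enumerate}
\item
$\big| |G_j| - j\Delta \big| \leq \sB$ and $\gp{G_j}{x} \geq j\Delta -
\sB$.
\item
If the axis of $z$ in $\widetilde{G}_j$ contains a route of length
$3\vol(G_j)$, then $\gp{z}{x} \geq j\Delta - \sB$.
\item
If $\gp{z}{x} \geq j\Delta + \sB$, then there is a graph $G$ on the
folding path, no later than $G_j$, so that the axis of $z$ in
$\widetilde{G}$ contains a route of length $3\vol(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Theorem~\ref{Thm:BF}.  Take a folding path starting near $x$.
By the Morse lemma it is at bounded Hausdorff distance from a geodesic
$[o, x]$, and distance from $o$ is non-increasing along it, up to a
bounded error.  A point of $[o, x]$ closest to $z$ has distance
$\gp{z}{x}$ from $o$, up to a bounded error.  So
Theorem~\ref{Thm:BF}(5) implies that $|G_{\lt(z)}|$ and $\gp{z}{x}$
differ by a bounded amount.

These bounds depend only on $n$.  Take $\sB$ large compared to them.
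For $j \geq 1$ let $G_j$ be a graph of the path closest to the point of
$[o, x]$ at distance $j\Delta$ from $o$.  The ordering and (1) follow.
In (2) the time $\lt(z)$ is no later than that of $G_j$, which gives
the lower bound on $|G_{\lt(z)}|$ and so on $\gp{z}{x}$.  In (3) the
time $\lt(z)$ must be strictly earlier than that of $G_j$, and we apply
the definition of $\lt(z)$.
\end{proof}

For every vertex $x$ fix one such sequence and call it the
\emph{splitting sequence} of $x$.  We write $V_j = \vol(G_j)$.  Note
that the maps go from $G_i$ to $G_j$ for $i \geq j$.

\begin{lemma}
\label{Lem:Step}
Suppose that $1 \leq j \leq k$.
\begin{enumerate}
\item
$V_j \geq \sM V_{j-1}$.
\item
Every embedded loop in $G_j$ has length greater than $\sM V_{j-1}$.
\item
The image of any wide legal loop of $G_j$ crosses every branch of
$G_{j-1}$.
\item
Every candidate $a$ of $G_j$ satisfies $\gp{a}{x} \geq j\Delta - 2\sB$.
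\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Sequence}(1) we have $d(G_j, G_{j-1}) \geq 8\sB$.
Since $\sK + \sK \log \sM \leq \sB$, item (1) follows from
Theorem~\ref{Thm:BF}(4).

An embedded loop of $G_j$ is primitive and within $\sB$ of $G_j$.  If
its length is at most $\sM V_{j-1}$ then so is its length in $G_{j-1}$.
By Theorem~\ref{Thm:BF}(2) it is then within $\sB$ of $G_{j-1}$, a
contradiction.

If the loop in (3) misses a branch of $G_{j-1}$, then it is conjugate
into a proper free factor $X$ represented by a subgraph of $G_{j-1}$.
By Lemma~\ref{Lem:WideNear} the factor $X$ is within $\sB$ of both
graphs.  This is again a contradiction.

Finally, a candidate is within $\sB$ of $G_j$, so (4) follows from
Lemma~\ref{Lem:Sequence}(1).
\end{proof}

\subsection{Surgery}

Call a route in $G_j$ \emph{long} if its length is at least $7V_j$.
Say that a route in $G_j$ \emph{fills} if, for every branch $b$ of
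$G_j$, it somewhere traverses $b$ and continues for at least $2V_j$ on
both sides.

\begin{lemma}
\label{Lem:Cross}
For $j \geq 1$, the image of any long route of $G_j$ fills $G_{j-1}$.
\end{lemma}

\begin{proof}
Let $P$ be the route.  Remove length $V_j$ from each end, and then
remove any partial branches at the ends.  What remains is an edge path
of length at least $3V_j$, so it is not wide.  Choose two occurrences
of one oriented branch that are as close together as possible.  The
subpath $c$ from the start of the first to the start of the second
closes up to form a wide legal loop.

Let $b$ be a branch of $G_{j-1}$.  By Lemma~\ref{Lem:Step}(3) the image
of $c$ passes through an interior point of $b$.  The image of $P$ is
immersed, and it continues for at least $V_j \geq 3V_{j-1}$ on both
sides of that point.  So it traverses $b$, with the required margins.
\end{proof}

\begin{corollary}
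\label{Cor:Branch}
If $i \geq j + 2$ then the image of the longest branch of $G_i$ fills
$G_j$.
\end{corollary}

\begin{proof}
This branch has length at least $\sM V_{j+1} / (3n - 3) \geq 7V_{j+1}$.
So its image in $G_{j+1}$ is long.
\end{proof}

\section{Deep words}
\label{Sec:Words}

A \emph{word} is a nontrivial immersed edge path in $R$.  One path
\emph{contains} another if the second, or its reverse, is a subpath of
the first.  A conjugacy class contains a word if the projection to $R$
of its axis does.

\begin{definition}
A word $w$ is \emph{$t$--deep} if $\gp{z}{z'} \geq t$ for all primitive
classes $z, z'$ containing $w$.  It is \emph{$t$--minimal} if, in
addition, no proper subword of $w$ is $t$--deep.
\end{definition}

These notions depend only on $R$ and $t$, and not on any splitting
sequence.  This is what allows us to compare different sequences.

\begin{lemma}
\label{Lem:Deep}
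Suppose that $(G_j)$ is the splitting sequence of $x$ and that $j \geq
1$.  The trace of any long route of $G_j$ contains, in its interior, a
$(j - 1)\Delta$--deep word.
\end{lemma}

\begin{proof}
Let $w$ be the longest word in the interior of the trace.  It is the
trace of a subroute $P$ of length at least $7V_j - 2 \geq 5V_j$.
Suppose that a primitive class $z$ contains $w$.  Then some lift of $P$
maps into the axis of $z$ in $\widetilde{R}$.  By
Lemma~\ref{Lem:Cancel}(3) the axis of $z$ in $\widetilde{G}_j$ contains
a route of length $3V_j$.  Lemma~\ref{Lem:Sequence}(2) gives $\gp{z}{x}
\geq j\Delta - \sB$.  By hyperbolicity, any two such classes have
Gromov product at least $j\Delta - 2\sB$.
\end{proof}

The next result compares the splitting sequences of two vertices.

\begin{proposition}
\label{Prop:Nest}
Suppose that $(G_j)$ and $(G'_j)$ are the splitting sequences of $x$
and $y$, and that $\gp{x}{y} \geq (j + 3)\Delta$.  Then some branch of
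$G'_{j+3}$ has a trace containing the trace of every branch of $G_j$.
\end{proposition}

\begin{proof}
Both sequences reach the index $j + 3$, because $|x|, |y| \geq
\gp{x}{y}$.  Let $a$ be a candidate of $G'_{j+3}$.  By
Lemma~\ref{Lem:Step}(4) and hyperbolicity,
\begin{equation}
\label{Eqn:Far}
|a| \geq \gp{a}{x} \geq (j + 3)\Delta - 3\sB \geq (j + 2)\Delta + \sB.
\end{equation}
Set $V = V_{j+1}$.  Let $A \subset \widetilde{G}_{j+1}$ and $A' \subset
\widetilde{R}$ be the axes of $a$, and let $f \from \widetilde{G}_{j+1}
\to \widetilde{R}$ be the usual map.

\begin{claim*}
The axis $A$ contains a route $Q$ of length $\sM V$.
\end{claim*}

By \eqref{Eqn:Far} and Lemma~\ref{Lem:Sequence}(3), there is a graph
$G$, no later than $G_{j+2}$ on the folding path of $x$, where the axis
of $a$ contains a route of length $3\vol(G)$.  Apply
Lemma~\ref{Lem:Cancel}(2) to the map $G \to G_{j+1}$.  We find a route
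in $A$ of length $\vol(G) \geq V_{j+2} \geq \sM V$, as claimed.

\begin{claim*}
$\ell_R(a) \geq (\sM - 3)V$.
\end{claim*}

By \eqref{Eqn:Far} and Lemma~\ref{Lem:Sequence}(1) we have $d(a,
G_{j+1}) > \sB$.  So Theorem~\ref{Thm:BF}(2) implies that $a$
translates $A$ by more than $\sM V$.  Write $Q = [p, q]$, oriented in
the direction of translation.  Then $q$ lies in $[p, ap]$.  Since
$f(q)$ is at distance $\sM V$ from $f(p)$, \eqref{Eqn:BCC} shows that
$f(p)$ and $af(p)$ are at least $(\sM - 1)V$ apart.  By
Lemma~\ref{Lem:Cancel}(1) the point $f(p)$ is within $V$ of $A'$, so
they are at most $\ell_R(a) + 2V$ apart.  This proves the claim.

By Lemma~\ref{Lem:Cancel}(2) there is a subroute $Q' \subset Q$, of
length $(\sM - 3)V$, with $f(Q') \subset A'$.  The loop $a$ is legal
and wide in $G'_{j+3}$.  So $A'$ is divided into lifts of traces of
branches of $G'_{j+3}$, with at most $6n - 6$ division points per
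period.  By the second claim $f(Q')$ is no longer than one period.  So
the division points cut it into at most $6n - 5$ pieces.  One piece has
length at least
\[
\frac{42n - 3}{6n - 5} \, V \geq 7V.
\]
The projection of this piece to $R$ lies in the trace of a single
branch of $G'_{j+3}$.  It is also the trace of a long route of
$G_{j+1}$.  By Lemma~\ref{Lem:Cross} it contains the trace of every
branch of $G_j$.
\end{proof}

\section{The structure theorem}
\label{Sec:Structure}

\subsection{Induced tracks}

Fix $m \geq 3$.  In this section \emph{deep} and \emph{minimal} mean
$(m - 2)\Delta$--deep and $(m - 2)\Delta$--minimal.  Suppose that
$(G_j)$ is the splitting sequence of a vertex $x$ with $|x| \geq
m\Delta$.  Whenever we mention an index, we assume that the sequence
reaches it.

Call a branch of $G_m$ \emph{major} if its length is at least
$7V_{m-1}$, and \emph{minor} otherwise.  A \emph{connector} is a route
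in $G_m$ made of a major branch, then a possibly empty sequence of
minor branches, and then a major branch.  We identify a connector with
its reverse.  Set
\[
\sN = \binom{6n - 6}{2} = (3n - 3)(6n - 7).
\]

\begin{lemma}
\label{Lem:Forest}
The minor branches form a forest, and there are at most $\sN$
connectors.  The trace of every major branch contains a deep word in
its interior.
\end{lemma}

\begin{proof}
An embedded loop of minor branches would have length less than $7(3n -
3)V_{m-1} < \sM V_{m-1}$, contrary to Lemma~\ref{Lem:Step}(2).

The middle part of a connector is an immersed path in this forest, so
it is determined by its endpoints.  Hence a connector is determined by
the two ends of major branches that it joins.  These ends are distinct,
since the connector is immersed.  There are at most $6n - 6$ ends, which
gives the bound.

Finally, the image of a major branch in $G_{m-1}$ is long, so
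Lemma~\ref{Lem:Deep} applies.
\end{proof}

\begin{definition}
For $j > m$ the \emph{induced track} $\calI_j(x)$ is the set of
connectors that are contained in the image of some branch of $G_j$.
The \emph{label} $\calL_j(x)$ is the set of minimal words that are
contained in the trace of some connector in $\calI_j(x)$.
\end{definition}

The induced track lives in a graph that depends on $x$.  The label is
just a set of words in $R$.

\begin{lemma}
\label{Lem:Induced}
Suppose that $i \geq j + 2$.
\begin{enumerate}
\item
If $j > m$ then $\calI_j(x) \subset \calI_i(x)$.
\item
If $j \geq m$ then every minimal word in the trace of a branch of $G_j$
belongs to $\calL_i(x)$.
\item
If $i \geq m + 2$ then $\calL_i(x)$ and $\calI_i(x)$ are nonempty.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the image in $G_m$ of the longest branch of $G_i$.  Let $b$
be any branch of $G_j$, where $j \geq m$.  By
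Corollary~\ref{Cor:Branch} the route $E$ contains the image of $b$, and
continues for at least $2V_j \geq 2V_m$ on both sides of it.  This
proves (1).

Suppose that $w$ is a minimal word in the trace of $b$.  Then $w$ is
the trace of a subroute $P \subset E$, which again has margins of at
least $2V_m$.  Each margin contains an entire major branch.  To see
this, note that it takes length at most $V_m$ to reach a vertex, and at
most another $V_m$ to cross the forest and the next major branch.

On the other hand, $P$ contains no entire major branch.  Otherwise, by
Lemma~\ref{Lem:Forest}, a proper subword of $w$ would be deep.  Let $e$
be the last major branch along $E$ that begins at or before the start
of $P$, and let $e'$ be the next major branch along $E$.  Then $P$ ends
before $e'$ does.  So $P$ lies in the connector running from $e$ to
$e'$.  This connector is contained in $E$, and so belongs to
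$\calI_i(x)$.  This proves (2).

Since $G_m$ is not a forest, it has a major branch.  The trace of that
branch contains a deep word, and hence a minimal one.  Now (3) follows
from (2), with $j = m$.
\end{proof}

\begin{lemma}
\label{Lem:Interleave}
If $j > m$ and $\gp{x}{y} \geq (j + 5)\Delta$ then $\calL_j(x) \subset
\calL_{j+5}(y)$.
\end{lemma}

\begin{proof}
Let $(G'_j)$ be the splitting sequence of $y$.  A word $w \in
\calL_j(x)$ lies in the trace of a branch of $G_j$.  By
Proposition~\ref{Prop:Nest} it lies in the trace of a branch of
$G'_{j+3}$.  Now apply Lemma~\ref{Lem:Induced}(2) to $y$.
\end{proof}

\begin{lemma}
\label{Lem:Locate}
Suppose that $i, j > m$, that $|x| \geq (j + 1)\Delta$, and that $|y|
\geq (i + 1)\Delta$.  If $\calL_j(x)$ meets $\calL_i(y)$ then
$\gp{x}{y} \geq (m - 3)\Delta$.
\end{lemma}

\begin{proof}
Let $w$ be a common word and let $a$ be a candidate of $G_{j+1}$.  By
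Lemma~\ref{Lem:Step}(3) the image of $a$ is a legal loop crossing every
branch of $G_j$.  So the primitive class $a$ contains $w$.  By
Lemma~\ref{Lem:Step}(4) we have $\gp{a}{x} \geq (m - 2)\Delta$.  In the
same way there is a primitive class $a'$ containing $w$, with
$\gp{a'}{y} \geq (m - 2)\Delta$.  As $w$ is deep, $\gp{a}{a'} \geq (m -
2)\Delta$.  Hyperbolicity gives $\gp{x}{y} \geq (m - 2)\Delta - 2\sK$.
\end{proof}

\subsection{Covers}

We can now state and prove the structure theorem.

\begin{theorem}
\label{Thm:Structure}
For every $n \geq 3$ there is a constant $\sC = \sC(n)$ with the
following property.  For every $t \geq 0$ the set
\[
\calF^t = \{ x \in \calF_n : |x| \geq t + \sC \}
\]
has a cover $\calU_t$ so that:
\begin{itemize}
\item
The multiplicity of $\calU_t$ is at most $\sN$.
\item
If $x$ and $y$ lie in a common member of $\calU_t$ then $\gp{x}{y} \geq
t$.
\item
For every $x \in \calF^t$, a single member of $\calU_t$ contains all
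vertices $y$ with $\gp{x}{y} \geq t + \sC$.
\end{itemize}
\end{theorem}

\begin{proof}
Set $\sC = (10\sN + 10)\Delta$.  Let $m$ be the least integer with $(m
- 3)\Delta \geq t$.  Then
\begin{equation}
\label{Eqn:Room}
t + \sC \geq (m + 10\sN + 6)\Delta.
\end{equation}
Define $J = \{ m + 5, m + 10, \ldots, m + 10\sN + 5 \}$.  By
\eqref{Eqn:Room}, every $x \in \calF^t$ has $|x| \geq (j + 1)\Delta$
for all $j \in J$.  For any set of words $\calL$ define
\[
U(\calL) = \{ x \in \calF^t : \calL_j(x) = \calL
                 \text{ for some } j \in J \}.
\]
The cover $\calU_t$ consists of the nonempty sets of this form.

Fix $x \in \calF^t$.  By Lemmas~\ref{Lem:Forest}
and~\ref{Lem:Induced}, the tracks $\calI_j(x)$, for $j \in J$, form an
increasing chain of nonempty subsets of a set with at most $\sN$
elements.  So they take at most $\sN$ values.  The same is then true of
the labels $\calL_j(x)$.  This bounds the multiplicity.

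Labels are nonempty, by Lemma~\ref{Lem:Induced}(3).  So the second
conclusion follows from Lemma~\ref{Lem:Locate}.

For the third conclusion, consider the $\sN + 1$ indices
\[
m + 5, \quad m + 15, \quad \ldots, \quad m + 10\sN + 5.
\]
Two consecutive ones, $j$ and $j + 10$, give the same induced track for
$x$.  Thus $\calL_j(x) = \calL_{j+10}(x)$.  Suppose that $\gp{x}{y}
\geq t + \sC$, so that $y \in \calF^t$.  By \eqref{Eqn:Room} we may
apply Lemma~\ref{Lem:Interleave} twice, obtaining
\[
\calL_j(x) \subset \calL_{j+5}(y) \subset \calL_{j+10}(x) = \calL_j(x).
\]
Since $j + 5 \in J$, the vertex $y$ lies in $U(\calL_j(x))$.  The index
$j$ does not depend on $y$, so the proof is complete.
\end{proof}

\section{Applications of the structure theorem}
\label{Sec:Applications}

\subsection{Asymptotic dimension}

\begin{theorem}
\label{Thm:Asdim}
For every $n \geq 3$ the free factor complex $\calF_n$ has asymptotic
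dimension less than $36n^2$.  Moreover, the covers witnessing this at
scale $r$ have diameter bounded by an affine function of $r$.
\end{theorem}

\begin{proof}
Fix $r \geq 0$ and set $L = \sC + 2r$.  For $i \geq 0$ define the
annulus
\[
Z_i = \{ x : iL \leq |x| < (i + 2)L \}.
\]
For $i \geq 1$ we have $Z_i \subset \calF^{(i-1)L}$.  Cover $\calF$ by
$Z_0$ together with the sets $Z_i \cap U$, for $i \geq 1$ and $U \in
\calU_{(i-1)L}$.  Each vertex lies in at most two annuli, so the
multiplicity is at most $2\sN$.

The set $Z_0$ has diameter at most $4L$.  If $x$ and $y$ lie in $Z_i
\cap U$ then
\[
d(x, y) = |x| + |y| - 2\gp{x}{y} \leq 2(i + 2)L - 2(i - 1)L = 6L.
\]

Finally, consider the ball of radius $r$ about a vertex $x$.  As $2r
\leq L$, it lies in some $Z_i$.  If $i \geq 1$ then every $y$ in the
ball has
\[
\gp{x}{y} \geq iL - r/2 \geq (i - 1)L + \sC.
\]
So the ball lies in a single $U \in \calU_{(i-1)L}$.  Thus the
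asymptotic dimension is at most $2\sN - 1 < 36n^2$.
\end{proof}

\subsection{The boundary}

A hyperbolic space is \emph{visual} if there is a constant $D$ so that
every point $x$ has $|x| \leq \gp{x}{\xi} + D$ for some boundary point
$\xi$.  Buyalo~\cite{Buyalo06} proved that a visual hyperbolic space,
whose boundary has capacity dimension $k < \infty$ in a visual metric,
embeds quasi-isometrically in a product of $k + 1$ simplicial trees.

\begin{theorem}
\label{Thm:Trees}
For every $n \geq 3$ set $\sN = (3n - 3)(6n - 7)$.  The boundary $\bdy
\calF_n$ has capacity dimension at most $\sN - 1$.  The complex
$\calF_n$ embeds quasi-isometrically in a product of $\sN$ simplicial
trees, and so has asymptotic dimension at most $\sN < 18n^2$.
\end{theorem}

\begin{proof}
Extend the Gromov product to $\calF \cup \bdy \calF$, and choose
$\delta$ so that the hyperbolicity inequality holds there.  A visual
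metric is comparable to $e^{-\epsilon \gp{\xi}{\eta}}$, for some
$\epsilon > 0$.

Fix $t \geq 0$.  For every $\xi \in \bdy \calF$ choose a vertex $x_\xi$
with $\gp{\xi}{x_\xi} \geq t + \sC + 2\delta$.  Note that $x_\xi \in
\calF^t$.  For $U \in \calU_t$ define $U^\infty = \{ \xi : x_\xi \in U
\}$.  These sets cover $\bdy \calF$ with multiplicity at most $\sN$.
Any two points of $U^\infty$ have Gromov product at least $t -
2\delta$.

Now fix $\xi$.  If $\gp{\xi}{\eta} \geq t + \sC + 2\delta$ then
$\gp{x_\xi}{x_\eta} \geq t + \sC$.  So all such $\eta$ lie in a single
$U^\infty$.  Therefore the interiors of the sets $U^\infty$ have
diameter at most $c_1 e^{-\epsilon t}$, and every open ball of radius
$c_2 e^{-\epsilon t}$ lies in one of them.  Here $c_1$ and $c_2$ are
positive and independent of $t$.  This bounds the capacity dimension.

The group $\Out(F_n)$ acts on $\calF$ with finitely many orbits of
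vertices, and it contains a loxodromic element~\cite[Theorem~9.3]{BF14}.
So every vertex $x$ is uniformly close to a translate of one fixed
bi-infinite quasi-geodesic.  One of the two ends $\xi$ of that
translate has $\gp{x}{\xi} \geq |x| - D$, for a uniform $D$.  Thus
$\calF$ is visual and Buyalo's theorem applies.  A product of $\sN$
trees has asymptotic dimension at most $\sN$.
\end{proof}

\subsection{The intersection graph}

A map $\psi$ between geodesic spaces is \emph{alignment preserving} if,
whenever $y$ lies on a geodesic from $x$ to $z$, the sum $d(\psi x,
\psi y) + d(\psi y, \psi z)$ exceeds $d(\psi x, \psi z)$ by a uniformly
bounded amount.  The intersection graph of $F_n$ is quasi-isometric to
the co-surface graph.  It is hyperbolic, and it receives a coarsely
Lipschitz, coarsely surjective, alignment preserving map from
$\calF_n$; see~\cite[Section~4]{DT17}.

\begin{theorem}
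\label{Thm:Quotient}
Suppose that $\calY$ is a hyperbolic graph and that $\psi \from \calF_n
\to \calY$ is coarsely Lipschitz, coarsely surjective, and alignment
preserving.  Then $\calY$ has asymptotic dimension less than $36n^2$.
In particular this holds for the intersection graph.
\end{theorem}

\begin{proof}
Replace $d$ by the pseudometric $d_\calY(\psi x, \psi y)$, and allow
the constants to depend on $\psi$ and $\calY$.  We check that
Lemmas~\ref{Lem:WideNear} and~\ref{Lem:Sequence} and
Theorem~\ref{Thm:BF} still hold, as these are our only sources of
information about the metric.

All upper bounds on distance survive, because $\psi$ is coarsely
Lipschitz.  Since $\psi$ is also alignment preserving, it sends
geodesics, and hence folding paths, to uniform unparameterized
quasi-geodesics.  It therefore sends a coarse center of a geodesic
triangle to a coarse center of the image triangle.  A point of a
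folding path closest to $z$ is a coarse center for $z$ and the two ends
of the path.  So Theorem~\ref{Thm:BF}(5) survives as well.
Lemma~\ref{Lem:Sequence} now follows as before, with geodesics taken in
$\calY$.

The proofs of Theorems~\ref{Thm:Structure} and~\ref{Thm:Asdim} then
apply without change, with the same $\sN$.  As $\psi$ is coarsely
surjective, the bound holds for $\calY$.
\end{proof}

\begin{remark}
\label{Rem:Other}
The argument does not cover the free splitting complex or the cyclic
splitting complex.  A folding path can travel far in these complexes
while a loop stays short.  The minor branches then need not form a
forest, and there may be infinitely many connectors.  We also have no
reason to think that the quadratic bound is sharp; the topological
dimension of $\bdy \calF_n$ grows at most linearly~\cite{BHW20}.
\end{remark}

\end{document}
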